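\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf A}
\newcommand{\C}{\mathbf C}
\renewcommand{\P}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\sO}{\mathscr O}
\newcommand{\sR}{\mathscr R}
\newcommand{\sU}{\mathscr U}
\newcommand{\sV}{\mathscr V}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\CH}{\mathrm{CH}}
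\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\bXi}{\overline\Xi}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\emptyset}{\varnothing}

\title[Real one-cycles on rationally connected varieties]
{On the space of one-cycles of a real rationally connected variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute all the homotopy groups of the space of real $1$-cycles on a
smooth projective real variety $X$ that is geometrically rationally
connected: they are equivariant cohomology groups of
$X(\C)\setminus X(\R)$. In degree $0$, this turns the surjectivity asserted
by the real integral Hodge conjecture into a classification of real
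$1$-cycles up to deformation. We deduce a relative theorem for rationally
connected fibrations with a rational section over an arbitrary base, and a
bound on the level of $\R(X)$ when $X(\R)=\emptyset$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth projective variety of dimension $d$ over $\R$ and let
$G=\Gal(\C/\R)$. The equivariant cycle class map
\[
\cl:\CH_1(X)\to H^{2d-2}_G(X(\C),\Z(d-1))_0
\]
lands in the subgroup of equivariant cohomology defined by a topological
condition along $X(\R)$. The \emph{real integral Hodge conjecture for
$1$-cycles} of Benoist and Wittenberg \cite{BW1} asks whether its image
contains every Hodge class. They proved it for conic bundles over a base that
satisfies it, for Fano threefolds without real points and for many del Pezzo
fibrations \cite[Theorems 6.1, 7.1 and 8.1]{BW2}.

Over $\R$, these theorems were recently superseded by Wu \cite{Wu}, who
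showed that the conjecture passes from the base to the total space of any
rationally connected fibration. In particular, it holds for rationally
connected varieties. For complex rationally connected varieties, more is
known. Hu and Wu \cite{HW1,HW2} proved that $1$-cycles modulo algebraic
equivalence form the group $H_2(X(\C),\Z)$ (see also Tian and Xu \cite{TX}),
and then computed the higher homotopy groups of the space of $1$-cycles
\cite{HW3}.

The results of \cite{BW2} and \cite{Wu} just quoted describe the image of
$\cl$. We determine its kernel, and indeed all the homotopy groups of the
topological group $\sZ_1(X)$ of real $1$-cycles. These are the real Lawson
homology groups of dos Santos \cite{dS}. They come with cycle maps $\Phi_k$,
which we recall in \S\ref{subsec:cyclemap}.

\begin{introthm}[see Theorem \ref{thm:main}]
\label{th:A}
Let $X$ be a smooth projective variety of dimension $d\geq1$ over $\R$ such
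that $X_\C$ is rationally connected. For every $k\geq0$, the cycle map
\[
\Phi_k:\pi_k(\sZ_1(X))\to H^{2d-2-k}_G(X(\C)\setminus X(\R),\Z(d-1))
\]
is an isomorphism.
\end{introthm}

The real integral Hodge conjecture for $X$ is the surjectivity of $\Phi_0$.
Its bijectivity says that two real $1$-cycles can be deformed into one another
over $\R$ exactly when their equivariant classes agree. In terms of Chow
groups, it reads as follows.

\begin{introthm}[see Corollary \ref{cor:chow}]
\label{th:B}
Under the same assumptions, the sequence
\[
\CH_1(X_\C)_{\alg}\xrightarrow{N_{\C/\R}}\CH_1(X)\xrightarrow{\ \cl\ }
H^{2d-2}_G(X(\C),\Z(d-1))_0\to0
\]
is exact. In particular, the kernel of $\cl$ is divisible.
\end{introthm}

For any $X$, the maps $\Phi_k$ fit into a long exact sequence whose remaining
terms we denote by $K_j(X)$. The group $K_2(X)$ is the cokernel of $\cl$, and
Theorem \ref{th:A} says that $K_j(X)=0$ for $j\geq2$.

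\begin{introthm}[see Theorem \ref{thm:fibration}]
\label{th:C}
Let $f:X\to B$ be a morphism of smooth projective irreducible varieties over
$\R$ with rationally connected geometric generic fibre. If $f$ has a rational
section, then $f_*:K_j(X)\to K_j(B)$ is an isomorphism for all $j\geq2$.
\end{introthm}

We also deduce that $-1$ is a sum of $2^{d-1}$ squares in $\R(X)$ if $X$ is
as in Theorem \ref{th:A}, has no real point and has dimension $d\geq3$
(Corollary \ref{cor:level}).

The complex theorem of \cite{HW3} is an input to our proof. One cannot descend
from it to $\R$ formally, since the surjectivity of $\cl$ already fails over
non-archimedean real closed fields \cite[\S9.2]{BW2}. The closest earlier
results in the direction of injectivity are those of \cite[\S5]{BW1} on
threefolds, and Wu's theorem that $\CH_0=\Z$ for rationally connected
varieties over the function field of a real curve without real points
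\cite{Wu}. We use neither of them.

Our strategy is to show that the failure of $\Phi_k$ to be bijective depends
only on the set $\pi_0(X(\R))$. This reduces Theorem \ref{th:A} to the case of
a conic bundle surface. We work with $1$-cycles on $X\times\P^1$ modulo norms
from the two double covers $y^2=-1$ and $y^2=1+z^2$ of $\P^1$. Two maps from a
family of curves to $X$, which send real points to the same components of
$X(\R)$, can be made to agree outside a few small discs on each curve. Locally
on the parameter space, these discs lift to one or the other double cover, and
this lets us deform the difference of the two maps into a norm. A fibre
product of covers performs all these local deformations at once.

The maps so obtained are only continuous. We make them algebraic by inserting
many small rational curves. This technique is due to Gournay \cite{Gou} and to
Du, Guo and Xie \cite{DGX}; parametric and equivariant forms appear in
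\cite{HW2,HW3,Wu}. We prove a version for families of curves that may be
singular, non-reduced and non-flat.

Section \ref{sec:spaces} sets up the spaces of cycles.
Section \ref{sec:approx} contains the approximation theorem, and
\S\ref{sec:norms} treats cycles modulo norms. Theorems \ref{th:A} and
\ref{th:B} are proved in \S\ref{sec:RC}, and Theorem \ref{th:C} in
\S\ref{sec:fibrations}. We do not know how to dispense with the section in
Theorem \ref{th:C} for $j\geq3$ (Question \ref{q:section}).

\bigskip
\emph{Notation.}
Varieties are quasi-projective over $\R$, and we also view $X_\C$ as a variety
over $\R$. We call $X$ \emph{rationally connected} if it is smooth and
projective and $X_\C$ is rationally connected. In that case $X(\C)$ is simply
connected and a very free rational curve passes through each of its points
(see \cite[Chapter 4]{Deb} and \cite[IV.3.9]{Kol}). The words
\emph{invariant} and \emph{equivariant} refer to $G$. We write
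$\Pi\subset\P^1(\C)$ for the closed upper half-sphere, so that
$\partial\Pi=\P^1(\R)$.

\section{Spaces of real one-cycles}
\label{sec:spaces}

\subsection{Cycle groups}

A \emph{parameter space} is a compact semi-algebraic set. Morphisms of
parameter spaces are continuous and semi-algebraic.

\begin{defn}
A \emph{cycle group} is an abelian group $A$ together with a group $A(T)$ of
maps $T\to A$, called \emph{families}, for each parameter space $T$. We
require that constant maps be families, that families be stable under
pull-backs and finite disjoint unions, and that the zero locus of a family be
closed and semi-algebraic. Morphisms of cycle groups are homomorphisms that
preserve families.
\end{defn}

The image of a family is the quotient of $T$ by a closed semi-algebraic
equivalence relation, hence is a parameter space \cite{Bru}. We call such
images the \emph{pieces} of $A$, and we set
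$\pi_k(A)=\varinjlim\pi_k(P,0)$, where $P$ runs over the pieces containing
$0$. An \emph{equivalence} is a morphism inducing bijections on all $\pi_k$.
A complex $\cdots\to A_1\to A_0\to0$ of cycle groups is \emph{exact with
bounds} if every piece of $A_n$ killed by the differential is contained in the
image of a piece of $A_{n+1}$.

\begin{example}
If $Y$ is projective, the group $\sZ_p(Y)$ of $p$-cycles on $Y$ is a cycle
group. Its families are the differences of two morphisms to the real loci of
Chow varieties, and its homotopy groups are those of the usual topological
group of real cycles. If $U=Y\setminus Y'$ with $Y'$ closed, we set
$\sZ_p(U)=\sZ_p(Y)/\sZ_p(Y')$. Its pieces only depend on $U$. Here and below,
the families of a quotient are the images of families. Proper push-forwards,
and pull-backs by finite flat covers varying in a family, preserve families
(see \cite{FG}).
\end{example}

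The next lemma is a semi-algebraic form of the recognition principle of
Friedlander and Walker \cite{FW}. We write $\Delta^\bullet$ for the standard
simplices.

\begin{lem}
\label{lem:descent}
\begin{enumerate}[(i)]
\item If $A$ is a cycle group, then $\pi_k(A)=H_k(A(\Delta^\bullet))$. In
particular, each class in $\pi_k(A)$ is represented by a family on $\Delta^k$
that vanishes on $\partial\Delta^k$.
\item If $A_*$ is exact with bounds, the total complex of
$A_*(\Delta^\bullet)$ is acyclic.
\end{enumerate}
\end{lem}

\begin{proof}
Endow parameter spaces with the topology whose coverings are the finite
jointly surjective families. We claim that $F(\Delta^\bullet)$ is acyclic for
every abelian presheaf $F$ whose associated sheaf vanishes.

Let $C^*(T)$ be the complex of semi-algebraic singular cochains of $T$ with
values in $\Q/\Z$. Then
$\mathrm{Hom}(F,C^*)=\mathrm{Hom}(F(\Delta^\bullet),\Q/\Z)$, so that $C^*$ is
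a complex of injective presheaves. It satisfies descent for hypercoverings, by
proper cohomological descent \cite[\S5.3]{Del}. Hence it is quasi-isomorphic,
as a complex of presheaves, to a bounded below complex of injective sheaves.
Thus $\mathrm{Hom}(F,C^*)$ is acyclic, which proves the claim.

Let $\widetilde A(T)$ be the group of morphisms from $T$ to pieces of $A$.
The complex $\widetilde A(\Delta^\bullet)$ computes $\pi_*(A)$. If
$\phi:P\to A$ is a family, a morphism $T\to\phi(P)$ becomes a family on the
covering $T\times_AP$ of $T$. The claim applied to $\widetilde A/A$ gives (i).
The same fibre product shows that the claim applies to the homology presheaves
of $A_*$, which gives (ii).
\end{proof}

\subsection{The cycle map}
\label{subsec:cyclemap}

We use the homotopy invariance of cycle spaces: for any variety $U$, the flat
pull-back
\begin{equation}
\label{eq:homotopy}
\sZ_0(U)\to\sZ_1(U\times\A^1)
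\end{equation}
is an equivalence (see \cite{FG} over $\C$ and \cite{dS} over $\R$).

A curve in $U\times\P^1$ is \emph{vertical} if it does not dominate $\P^1$.
Let $\sV(U)\subset\sZ_1(U\times\A^1)$ be the subgroup generated by vertical
curves, and set
\[
\Xi(U)=\sZ_1(U\times\A^1)/\sV(U).
\]
If $F$ is one of $\sZ_p$, $\sV$, $\Xi$, we write $F^-(U)=F(U_\C)/F(U)$.

For a pointed parameter space $S$, let $A[S]=A\otimes(\Z[S]/\Z[\mathrm{pt}])$,
with the finite sums $\sum a_i(t)\otimes[s_i(t)]$ as families. This group is
contractible if $S$ is. Writing the circle $\partial\Pi$, pointed at $\infty$,
as a quotient of an interval, we get $\pi_{k+1}(A[\partial\Pi])=\pi_k(A)$. The
sequence
\[
0\to\sZ_1(U)[\partial\Pi]\to\sZ_1(U_\C)[\Pi]\to\sV^-(U)\to0
\]
is exact with bounds. It therefore yields
\begin{equation}
\label{eq:deloop}
\pi_k(\sZ_1(U))=\pi_{k+2}(\sV^-(U))\qquad(k\in\Z).
\end{equation}
Set $H_j^-(U)=\pi_j(\sZ_0^-(U))$ and $K_j(U)=\pi_j(\Xi^-(U))$. By
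\eqref{eq:homotopy} and \eqref{eq:deloop}, the inclusion of $\sV^-(U)$ in
$\sZ_1^-(U\times\A^1)$ gives a long exact sequence
\begin{equation}
\label{eq:les}
\cdots\to K_{k+3}(U)\to\pi_k(\sZ_1(U))\xrightarrow{\Phi_k}H^-_{k+2}(U)
\to K_{k+2}(U)\to\cdots,
\end{equation}
which is functorial for proper morphisms. The map $\Phi_k$ is the cycle map of
\cite{dS}. For a complex variety, it is the usual cycle map of Lawson homology
\cite{FG}, and $K_j(U_\C)=\pi_j(\Xi(U_\C))$.

Let $X$ be smooth and projective of dimension $d$. The Dold--Thom theorem with
twisted coefficients and Lefschetz duality give
\[
H_j^-(X)=H_j^G(X(\C),X(\R);\Z(1))=H^{2d-j}_G(X(\C)\setminus X(\R),\Z(d-1)).
\]
By \cite[\S1.3]{BW1}, the restriction map
\begin{equation}
\label{eq:restriction}
H^i_G(X(\C),\Z(d-1))\to H^i_G(X(\C)\setminus X(\R),\Z(d-1))
\end{equation}
is onto. Its kernel maps isomorphically to the sum of the summands
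$H^p(X(\R),\Z/2\Z)$ of $H^i_G(X(\R),\Z(d-1))$ with $p<i-d$. For $i=2d-2$, the
vanishing of these components is the topological condition of
\cite[\S1.6]{BW1}. Hence
\begin{equation}
\label{eq:degreezero}
H_2^-(X)=H^{2d-2}_G(X(\C),\Z(d-1))_0.
\end{equation}
Under this identification $\Phi_0$ is induced by $\cl$. Indeed, by
functoriality it suffices to treat a smooth projective curve, for which the
assertion can be checked over $\C$.

\begin{thm}[Hu--Wu \cite{HW3}]
\label{thm:HW}
Let $Y$ be a smooth projective rationally connected variety over $\C$. The
cycle map $\pi_k(\sZ_1(Y))\to H_{k+2}(Y(\C),\Z)$ is bijective for all
$k\geq0$.
\end{thm}

If $X$ is rationally connected, it follows that
\begin{equation}
\label{eq:complex}
\pi_0(\Xi(X_\C))=\Z\quad\text{and}\quad\pi_j(\Xi(X_\C))=0\text{ for }j\geq1,
\end{equation}
the first isomorphism being the degree over $\P^1$. Consequently
\begin{equation}
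\label{eq:KXi}
K_{j+1}(X)=\pi_j(\Xi(X))\text{ for }j\geq1.
\end{equation}

\subsection{Birational invariance, and surfaces}

\begin{lem}
\label{lem:birational}
Projective bundles, and birational morphisms of smooth projective varieties,
induce isomorphisms on all the groups $K_j$.
\end{lem}

\begin{proof}
By \eqref{eq:homotopy}, \eqref{eq:deloop} and the analogue of
\eqref{eq:deloop} for $0$-cycles, flat pull-back gives an equivalence
$\sZ_0^-(U\times\A^1)\to\sV^-(U\times\A^1)$. Its composition with the
inclusion in $\sZ_1^-(U\times\A^2)$ is again an equivalence by
\eqref{eq:homotopy}. Hence $K_*(U\times\A^1)=0$.

The groups $K_*$ have localisation sequences, by Lemma \ref{lem:descent}.
Stratifying the base settles projective bundles, and then blow-ups with smooth
centres. A birational morphism $X'\to X$ is dominated by a composition of such
blow-ups $X''\to X$, so it is surjective on $K_*$. The same applies to
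$X''\to X'$, and the lemma follows.
\end{proof}

If $X$ is a point or a smooth projective curve, then $K_j(X)=0$ for $j\geq2$,
since $\sZ_1(X)$ is discrete and $\Phi_0$ is bijective.

\begin{lem}
\label{lem:surface}
Let $S$ be a rationally connected surface with $S(\R)\neq\emptyset$. Then
$K_j(S)=0$ for $j\geq2$.
\end{lem}

\begin{proof}
The effective divisors on $S$ form a disjoint union of real projective spaces.
The group $\sZ_1(S)$ is equivalent to their telescope \cite{LF}, which is
$\Pic(S)\times\P^\infty(\R)$. The map $\Phi_0$ is the isomorphism
$\Pic(S)\to H^2_G(S(\C),\Z(1))$ given by the exponential sequence. By
\eqref{eq:restriction}, we have $H_3^-(S)=\Z/2\Z$ and $H_j^-(S)=0$ for
$j\geq4$. It remains to see that $\Phi_1\neq0$.

Embed $S$ in a projective space, with degree $\delta$. A general linear
projection to $\P^2$ has degree $\delta$, and a general one whose centre
contains a real point of $S$ has degree $\delta-1$. By
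Lemma \ref{lem:birational}, we may thus assume that there is a morphism
$g:S\to\P^2$ of odd degree. The same lemma shows that $\Phi_1(\alpha)\neq0$,
where $\alpha$ generates $\pi_1(\sZ_1(\P^2))$. Then
$g_*\Phi_1(g^*\alpha)=\Phi_1(\alpha)\neq0$.
\end{proof}

\section{Algebraic approximation on families of curves}
\label{sec:approx}

\subsection{Main result}

Let $X$ be rationally connected of dimension $d\geq3$. Let $A$ be a projective
variety with a morphism $w:A\to\P^1$. Let $\sU\subset A(\C)\times X(\C)$ be an
invariant open set that contains $A(\C)\times(X(\C)\setminus X(\R))$.

Let $T$ be a contractible parameter space. Let $(Z_t)_{t\in T}$ be a
continuous family of effective real $1$-cycles on $A$, not necessarily
semi-algebraic, such that $w$ is constant on no component of any $Z_t$. We
write $Z\subset T\times A(\C)$ for the union of the supports. This set is
compact and has finite fibres over $T\times\P^1(\C)$.

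\begin{thm}
\label{thm:approx}
Let $u:Z\to X(\C)$ be a continuous equivariant map whose graph lies in
$T\times\sU$. Let $T_0\subset T$ be closed. Assume that over a neighbourhood
of $T_0$, the map $u$ agrees locally on $Z$ with morphisms $A_\C\to X_\C$.
Then there exist a finite invariant set $J\subset\P^1(\C)\setminus\P^1(\R)$
and a continuous equivariant map $\hat u:Z\setminus w^{-1}(J)\to X(\C)$ such
that:
\begin{enumerate}[(i)]
\item $\hat u$ is a rational map on each component of each $Z_t$, and
$\hat u=u$ over $T_0$;
\item the graphs $\widehat Z_t=(\Id,\hat u)_*Z_t$ have bounded degree and are
supported in one compact subset of $\sU$;
\item if $t_n\to t$ and the cycles $\widehat Z_{t_n}$ converge, their limit is
the sum of $\widehat Z_t$ and of the norm of an effective complex cycle.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{thm:approx}}

The proof has five steps. The first two replace maps from the singular curves
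$Z_t$ to $X$ by sections of a fixed vector bundle on $\P^1$.

\subsubsection{A bundle of algebras}

Embed $A$ in $\P^1\times\P^m$ over $\P^1$. The fibres of $Z_t$ over $\P^1$ are
$0$-cycles on $\P^m$ of a fixed degree $N$. The product of their points is a
nowhere vanishing section $r_t$ of $\sO(n)\otimes\Sym^N\C^{m+1}$ on $\P^1$. It
is well defined up to a scalar and, like the Chow form, varies continuously
with $t$. As $T$ is contractible, we may choose $r_t$ real and continuous in
$t$.

If $p=(t,w,[a])\in Z$, then $a$ divides $r_t(w)$. Set
$y(p)=a\otimes(r_t(w)/a)$. The coordinates $y_1,\dots,y_r$ of $y$ are
continuous sections of $\sO(n)$ on $Z$, holomorphic on each $Z_t$. Since
$y(p)\neq0$, the point $[a]$ is locally a holomorphic function of $y$. Let
$P_l(t,w,Y_l)$ be the characteristic polynomial of $y_l$ on the fibre of $Z_t$
over $w$. It is monic of degree $N$, with coefficients holomorphic in $w$ and
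continuous in $t$. Consider the algebras
\[
E_{t,w}=\C[Y_1,\dots,Y_r]/(P_1,\dots,P_r).
\]
The monomials $Y^\mu$ with $0\leq\mu_l<N$ identify them with the fibres of the
vector bundle $E=\bigoplus_\mu\sO(-n|\mu|)$. Only the multiplication depends
on $t$. A section of $E$ over $T\times\P^1(\C)$ restricts to a function on
$Z$. This restriction commutes with $\dbar$ on the dense subset where the
support of $Z_t$ is \'etale over $\P^1$.

Near a point $(t_0,w_0)$, the spectrum of $E_{t,w}$ splits into
\emph{clusters}, one around each point $p$ of the spectrum of $E_{t_0,w_0}$.
A function of $y$ that is holomorphic near the cluster of $p$, extended by
zero near the other clusters, has a class in $E_{t,w}$. By Hermite's
interpolation formula, this class depends holomorphically on the function and
on the coefficients of the $P_l$. We write $1_p$ for the class of the function
$1$. If $g$ is a section of $E^M$ and $F$ is holomorphic near the values of
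$g$ on the cluster, we write $1_pF(g)$ for the class of $F\circ g$.

\subsubsection{An initial section}

Embed $X$ in a projective space. Let $\widetilde X\subset\C^M$ be the smooth
affine variety of projectors of rank one whose image is a point of $X$. The
fibres of $\widetilde X\to X(\C)$ are affine subspaces of $\C^M$, and
orthogonal projectors define a continuous equivariant section $\varsigma$.
A real splitting of the normal bundle sequence of $\widetilde X$ gives an
equivariant holomorphic retraction onto $\widetilde X$ from a neighbourhood
$\Omega\subset\C^M$. We obtain an equivariant holomorphic submersion
$\varpi:\Omega\to X(\C)$.

Let $T_1$ be a compact neighbourhood of $T_0$ inside the open set over which
$u$ is locally algebraic. We construct an equivariant section $h$ of $E^M$,
smooth in $w$ with derivatives continuous in $(t,w)$, such that $h|_Z$ is
close to $\varsigma\circ u$ and such that $\varpi\circ h|_Z=u$ over $T_1$.

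Work first near $(t_0,w_0)$, on the cluster of a point $p\in Z$. If
$t_0\notin T_1$, take the constant $\varsigma(u(p))$, on a neighbourhood that
avoids $T_1$. If $t_0\in T_1$, take a lift of $u$ to $\widetilde X$ that is
holomorphic in $(w,y)$ and has the value $\varsigma(u(p))$ at $p$. Take zero
on the clusters that do not meet $Z$. Glue by a partition of unity on
$T\times\P^1(\C)$ and average under $G$. Over $T_1$, the values being averaged
at a point of $Z$ lie in one affine fibre of $\widetilde X$, so that $h$ is as
required. We take the approximation close enough for the graph of
$\varpi\circ h|_Z$ to lie in $T\times\sU$.

\subsubsection{Rational curves}

Let $p\in Z$ and $x=\varpi(h(p))$. Consider the manifold of very free maps
$\phi:\P^1_\C\to X_\C$ with $\phi(0)=x$. Since
$H^1(\P^1,\phi^*T_X(-2))=0$, the maps $\phi\mapsto\phi'(0)$ and
$\phi\mapsto\phi(\tau)$, for $\tau\neq0$, are submersions. The real
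codimension of $X(\R)$ is $d>2$. By Sard's theorem, almost all $\phi$ send
$\P^1(\C)\setminus\{0\}$ outside $X(\R)$. Choose $d$ such maps with linearly
independent derivatives at $0$.

As they are free, they extend to holomorphic maps
$\Psi_\nu:X_p\times\P^1(\C)\to X(\C)$ with $\Psi_\nu(x',0)=x'$, where $X_p$
is a small ball around $x$. We may assume that the vector fields
$v_\nu=\partial_\tau\Psi_\nu(\cdot,0)$ form a frame. We may also assume that
the product of a neighbourhood of $p$ with the images of the $\Psi_\nu$ is
relatively compact in $T\times\sU$. For $\xi$ in a small ball $\Omega_p$
around $h(p)$ and for $|\tau|$ small, choose vectors $V_\nu(\xi,\tau)\in\C^M$
and linear forms $L_\nu(\xi)$ on $\C^M$, holomorphic in their arguments, such
that
\begin{equation}
\label{eq:VL}
\partial_x\Psi_\nu\bigl(d\varpi_\xi V_\nu(\xi,\tau)\bigr)=\partial_\tau\Psi_\nu,
\qquad
d\varpi_\xi=\sum_\nu v_\nu(\varpi(\xi))\,L_\nu(\xi).
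\end{equation}
The derivatives of $\Psi_\nu$ are taken at $(\varpi(\xi),\tau)$.

Choose a coordinate $\zeta$ in which $\Pi$ is the closed unit disc. Near
$\Pi$, trivialise $E$ and identify $(0,1)$-forms with their coefficients.
Cover $T\times\Pi$ by finitely many small neighbourhoods $U$ of points
$(t_U,w_U)$, such that $h$ maps the cluster of each $p\in Z$ above
$(t_U,w_U)$ into a compact subset of $\Omega_p$. Let $(\theta_U)$ be a
subordinate smooth partition of unity. Let $I$ be the finite set of triples
$i=(U,p,\nu)$, with associated data $\Psi_i$, $V_i$, $L_i$. Let
$\lambda:T\to[0,1]$ be continuous, supported in $T_1$ and equal to $1$ on
$T_0$.

For a section $g$ of $E^M$ close to $h$ and an $E^M$-valued $(0,1)$-form
$\eta$, set
\[
c_i=\theta_U\,1_p\bigl(L_i(g)\eta-\lambda L_i(h)\dbar h\bigr).
\]
The term involving $\lambda$ vanishes on $Z$, because $\varpi\circ h$ is
holomorphic on $Z_t$ for $t\in T_1$. Hence \eqref{eq:VL} gives
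\begin{equation}
\label{eq:kernel}
\eta-\sum_{i\in I}c_iV_i(g,0)\in\Ker(d\varpi_g)
\quad\text{at every point of $Z$ above $\Pi$.}
\end{equation}

\subsubsection{The equation}

Fix disjoint closed discs of equal radius, indexed by $I$, in the open unit
square. Let $\chi$ be a smooth function equal to $1$ near $0$ and supported in
the open disc of that radius. The smooth function
$\rho=-(\partial\chi/\partial\bar\zeta)/(\pi\zeta)$ has integral $1$, by the
Cauchy--Pompeiu formula.

Tile the plane by squares of side $\eps$. Put a rescaled copy of our discs in
each square contained in the interior of $\Pi$. We get discs $D_j$ with
centres $\zeta_j$, each having a type $i=i(j)\in I$. On $D_j$, set
\[
\tilde c_j=1_p\cdot c_i(t,\zeta_j),\qquad
\rho_j=\rho\Bigl(\frac{\zeta-\zeta_j}\eps\Bigr),\qquad
\tau_j=\frac{\eps^2\,\tilde c_j}{\pi(\zeta-\zeta_j)}\,
\chi\Bigl(\frac{\zeta-\zeta_j}\eps\Bigr).
\]
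Here $c_i(t,\zeta_j)$ is viewed as a constant section. If it is non-zero and
$\eps$ is small, then $\{t\}\times D_j\subset U$, so these expressions make
sense. The section $\tilde c_j$ is holomorphic in $\zeta$. Thus
$\dbar\tau_j=-\rho_j\tilde c_j$ away from $\zeta_j$. Moreover
$\tau_j=O(\eps)$ on the support of $\rho_j$. Define a bounded form on $\Pi$,
extended by zero, by
\[
e=\sum_j\rho_j\,\tilde c_j\,V_{i(j)}(g,\tau_j)-\sum_ic_iV_i(g,0).
\]

Hodge theory for $E^M$, with invariant metrics, gives equivariant operators
$\mathcal P$ and $\mathcal K$ on $(0,1)$-forms such that
$\dbar\mathcal P=\Id+\mathcal K$, where $-\mathcal K$ is the harmonic
projection. Both are bounded from $L^8$ to $W^{1,8}$, hence compact from $L^8$
to the H\"older space $\mathscr C^{1/2}$. For $(\beta,\kappa)$ in a fixed
small ball of $\mathscr C^{1/2}\oplus\mathscr C^{1/2}$, take $g=h+\beta$ and
$\eta=\dbar h+\kappa$, and set
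\[
F_{t,\eps}(\beta,\kappa)=(\mathcal Pe,\mathcal Ke).
\]

We claim that $F_{t,\eps}\to0$ as $\eps\to0$, uniformly in
$(t,\beta,\kappa)$. On $\Pi$, we have
\[
e=\sum_i\Bigl(\sum_{i(j)=i}\rho_j-1\Bigr)c_iV_i(g,0)+O(\eps^{1/2}).
\]
The functions in parentheses are bounded and tend weakly to $0$. The sections
$c_iV_i(g,0)$ are bounded in $\mathscr C^{1/2}$, so they stay in a compact
subset of $\mathscr C^0$. Hence $e$ tends weakly to $0$ in $L^8$ along any
sequence of parameters with $\eps\to0$. The claim follows from the compactness
of $\mathcal P$ and $\mathcal K$.

The map $F_{t,\eps}$ is holomorphic in $(\beta,\kappa)$. By the Cauchy
estimates, its Lipschitz constant on the ball of half the radius also tends to
$0$. Let $\sigma$ denote conjugation. For a small $\eps$, which we now fix,
$F_{t,\eps}+\sigma F_{t,\eps}$ is a contraction of the invariant part of this
smaller ball. Its fixed point $(\beta,\kappa)$ depends continuously on $t$. If
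$t\in T_0$, all the $c_i$ vanish at $(0,0)$, which is therefore the fixed
point.

At the fixed point, $\dbar g=\eta+e+\sigma e$. In view of \eqref{eq:kernel},
we obtain
\begin{equation}
\label{eq:solved}
d\varpi_g\Bigl(\dbar g-\sum_j\rho_j\,\tilde c_j\,V_{i(j)}(g,\tau_j)\Bigr)=0
\quad\text{almost everywhere on $Z_t$ above $\Pi$.}
\end{equation}

\subsubsection{Conclusion}

Let $J$ consist of the $\zeta_j$ and their conjugates. Above $D_j$, on the
cluster specified by $i(j)$, set $\hat u=\Psi_{i(j)}(\varpi(g),\tau_j)$.
Elsewhere above $\Pi$, set $\hat u=\varpi(g)$. The two formulae agree where
$\tau_j=0$. Extending by conjugation, we get a continuous equivariant map on
$Z\setminus w^{-1}(J)$. It is equal to $u$ over $T_0$, and its graph is
relatively compact in $T\times\sU$.

By \eqref{eq:VL}, \eqref{eq:solved} and the chain rule for Sobolev functions,
$\hat u$ is holomorphic on $Z_t$ outside a finite set. It extends continuously
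to the normalisation of each component, because $\tau_j$ is meromorphic near
$\zeta_j$. This proves (i).

The homology class $(\varpi\circ g)_*[Z_t]$ is locally constant in $t$. Since
$X_p$ is contractible, $\hat u_*[Z_t]$ is obtained from it by adding the class
of a curve $\Psi_{i(j)}(x,\cdot)$ for each pole of each $\tau_j$. There are at
most $N$ poles above each $\zeta_j$, counted with multiplicities. This proves
(ii).

Finally, a limit as in (iii) agrees with $\widehat Z_t$ away from $w^{-1}(J)$,
by the continuity of $\hat u$. The difference is an effective real cycle lying
above $J$. It is a norm because $J$ has no real point. \qed

\section{One-cycles modulo norms}
\label{sec:norms}

\subsection{Main result}

Let $\alpha_\pm:C_\pm\to\P^1$ be the double covers $y^2=\pm(1+z^2)$. Thus
$C_+\simeq\P^1$, while $C_-$ is the conic without real points.

Let $Y$ be a projective variety with a morphism $z:Y\to\P^1$. An integral
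curve $C\subset Y$ is \emph{negligible} if $z$ is constant on $C$, or if $-1$
or $1+z^2$ is a square in $\R(C)$. A $1$-cycle is \emph{negligible} if all its
components of odd multiplicity are. The negligible effective cycles are the
push-forwards of effective cycles by the finite morphism
$Y_\C\sqcup(Y\times_{\P^1}C_+)\to Y$. They therefore form closed
semi-algebraic subsets of the Chow varieties. Finite flat pull-backs, and
push-forwards by morphisms over $\P^1$, preserve negligible cycles.

Let $\sU\subset Y(\C)$ be invariant, open and semi-algebraic. We denote by
$\sR(\sU)$ the group of real $1$-cycles supported in $\sU$, modulo negligible
ones. It is killed by $2$. We make it a cycle group by means of the families
of effective cycles supported in $\sU$. We write $\sR(Y)$ for $\sR(Y(\C))$.

\begin{thm}
\label{thm:norms}
Let $B$ be a projective variety with a morphism $z:B\to\P^1$. Let $X$ be
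rationally connected of dimension $\geq3$, and let
$c:B(\R)\to\pi_0(X(\R))$ be locally constant. Let $\sU\subset(B\times X)(\C)$
be the complement of the set of real points $(b,x)$ such that $x\notin c(b)$.
Then the push-forward $\sR(\sU)\to\sR(B)$ is an equivalence.
\end{thm}

We keep this notation throughout the section. The fibres $\sU_b\subset X(\C)$
are connected and simply connected, since their complements are submanifolds
of codimension $\geq3$. For $n\geq0$, let $\sU_n\subset(B\times X^n)(\C)$ be
the $n$-fold fibre product of $\sU$ over $B(\C)$. The theorem will follow by
descent from the next proposition.

\begin{prop}
\label{prop:graphs}
Let $n\geq1$ and let $u_0,u_1:B\times X^n\to X$ be two of the projections.
The graph embeddings $(\Id,u_0),(\Id,u_1):\sU_n\to\sU_{n+1}$ induce the same
map $\pi_k(\sR(\sU_n))\to\pi_k(\sR(\sU_{n+1}))$ for all $k$.
\end{prop}

Both proofs use the following lemma.

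\begin{lem}
\label{lem:oddcover}
Let $Y$ be a projective variety and let $\delta\geq1$. There is a subscheme
$D\subset Y\times\P^1$, finite and flat of odd degree over $Y$, such that no
fibre of the projection $w:D_\C\to\P^1_\C$ contains a curve of $Y_\C$ of
degree $\leq\delta$.
\end{lem}

\begin{proof}
Fix an odd integer $e\geq\dim Y$. Define $D$ by
$\sum_{i=0}^es_iw_0^iw_1^{e-i}=0$, where the $s_i$ are general real sections
of $\sO_Y(m)$. They have no common zero, so $D\to Y$ is finite and flat. For a
given curve $C$ and a given $w$, the inclusion $C\subset D_w$ imposes at least
$m+1$ linear conditions on the $s_i$. For large $m$, this exceeds the
dimension of the space of pairs $(C,w)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:graphs}}

Let $Y=B\times X^n$ and $T=\Delta^k$. By Lemma \ref{lem:descent}, a class in
$\pi_k(\sR(\sU_n))$ is given by a family $(\gamma_t)_{t\in T}$ of effective
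cycles supported in $\sU_n$, with $\gamma_t$ negligible for $t\in\partial T$.
We must show that the sum of its two graphs is null-homotopic relative to
$\partial T$.

Choose $D\to Y$ as in Lemma \ref{lem:oddcover}, with $\delta=\deg\gamma_t$.
Let $Z_t$ be the pull-back of $\gamma_t$ and let $Z\subset T\times D(\C)$ be
the union of the supports. For $p\in Z$, write $\sU_p$ for the fibre of $\sU$
over the image of $p$ in $B(\C)$. If $p$ is real, then $u_0(p)$ and $u_1(p)$
lie in the same component of $X(\R)$.

\subsubsection{Concentrating the difference}

The first step is a fragmentation argument in the spirit of Thurston
\cite{Thu}.

\begin{lem}
\label{lem:fragment}
There is a closed invariant subset $\Sigma\subset Z$, with finite fibres over
$T$, such that $u_1$ and $u_0$ are equivariantly homotopic on
$Z\setminus\Sigma$ through maps that send each $p$ into $\sU_p$.
\end{lem}

\begin{proof}
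Let $S=T\times\Pi$. A \emph{solution} on a subset of $S$ is a continuous
choice of paths from $u_1(p)$ to $u_0(p)$ in $\sU_p$, for the points $p\in Z$
above this subset, which is equivariant above $T\times\partial\Pi$.

Solutions exist near each point of $S$. Indeed, one can choose paths on the
finite fibre, equivariantly if the point lies in $T\times\partial\Pi$, and
extend them by short geodesics of an invariant metric. Since the $\sU_p$ are
simply connected, any two solutions are homotopic near any given point, if we
disregard equivariance during the homotopy. Fix finitely many solutions whose
domains form an open cover of $S$.

Identify $\Pi$ with a square, so that $S\subset\R^k\times\R^2$. Cut $\R^{k+2}$
into small cubes by a grid with generic directions. We may assume that each
cube carries one of our solutions, and that the solutions attached to adjacent
cubes are homotopic on their union. Let $\Sigma_0\subset S$ consist of the
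points that lie on a face of codimension $2$, or both on a wall and on
$T\times\partial\Pi$. By genericity, $\Sigma_0$ has finite fibres over $T$.

In $S\setminus\Sigma_0$, the walls and $T\times\partial\Pi$ trace pairwise
disjoint closed subsets. Near each wall, use the homotopy to alter the
solution on one side so that it matches the other. We get a solution on
$S\setminus\Sigma_0$, which we extend by conjugation. Take for $\Sigma$ the
inverse image of $\Sigma_0$ and of its conjugate.
\end{proof}

\subsubsection{Auxiliary covers}

Fix $t_0\in T$, and let $F\subset D(\C)$ be the finite invariant set
$\Sigma_{t_0}$. Write $z=[z_0:z_1]$ and $q=z_0^2+z_1^2$. Let $L$ be a
sufficiently ample line bundle on $D$. For real sections $a,a',b'$ of $L$ and
$b$ of $L\otimes z^*\sO(-1)$, consider the polynomial
\[
P(y)=\bigl((y-a)^2-qb^2\bigr)\bigl((y-a')^2+b'^2\bigr)
\]
on the total space of $L$. We prescribe the values of these sections on $F$.
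At a real point, take $b\neq0$, $a=b\sqrt q$, $a'=0$ and $b'\neq0$. At one
point of each conjugate pair, take $b=0$, $a\neq0$, $b'\neq0$ and
$a'=b'\sqrt{-1}$. Then $y=0$ is a simple root of $P$ at every point of $F$.

Write $P(y)=P(0)+yQ(y)$. For $s\in[-1,1]$, define a finite flat cover
$D_s\to D$ of degree $4$ inside $L\times\A^1$, with fibre coordinates
$(y,y')$, by
\[
D_s=
\begin{cases}
\{yQ(y)+sP(0)=0,\ y'=0\}&\text{if }s\geq0,\\
\{y=y'=0\}\sqcup\{Q(y)=0,\ y'=s\}&\text{if }s<0.
\end{cases}
\]
Pull-backs of cycles vary continuously with $s$. These covers have two further
properties.
\begin{enumerate}[(a)]
\item The pull-back of any cycle to $D_1$ is negligible. Indeed, each factor
of $P$ pulls a curve back to negligible curves, unless $b$ (resp.\ $b'$)
vanishes on this curve, in which case the multiplicity is even.
\item There is an invariant neighbourhood $U$ of $F$ over which $D_s$ has
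exactly one point near the zero section, for all $s$. This follows from
Rouch\'e's theorem, as $P(0)$ vanishes on $F$. We call this point
\emph{distinguished}. For $s<0$, we call the point $y=y'=0$ distinguished over
all of $D$.
\end{enumerate}

For $t$ near $t_0$, we have $\Sigma_t\subset U$. By compactness, we can choose
finitely many such data $(D^i_s,U_i)_{1\leq i\leq m}$ and open sets $T_i$
covering $T$, with $\Sigma_t\subset U_i$ for $t\in\overline{T_i}$. Choose
continuous functions $\lambda_i:T\to[0,2]$ supported in $T_i$, with
$\max_i\lambda_i=2$. For $r\in[0,1]$, let $Z'_{t,r}$ be the pull-back of $Z_t$
to the fibre product
\[
D^1_{r\lambda_1(t)-1}\times_D\cdots\times_DD^m_{r\lambda_m(t)-1}.
\]
This is a continuous family of effective cycles on a fixed projective variety
$A$ over $D$. By (a), the cycle $Z'_{t,1}$ is negligible for every $t$. The
cycle $Z'_{t,r}$ is also negligible whenever $t\in\partial T$.

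\subsubsection{The homotopy}

Choose a closed invariant neighbourhood $N$ of $\Sigma$ in $Z$, with
$N_t\subset U_i$ for $t\in\overline{T_i}$. Cut off the homotopy of
Lemma \ref{lem:fragment} near $\Sigma$. This deforms $u_1$, on all of $Z$, to
a map $u'$ that equals $u_0$ outside the interior of $N$.

Let $Z'$ be the union of the supports of the $Z'_{t,r}$. Among its points
above $N$, those whose $m$ coordinates are all distinguished form an open and
closed invariant subset, by (b). Define $u:Z'\to X(\C)$ to be the pull-back of
$u'$ on this subset and the pull-back of $u_0$ everywhere else. This map is
equivariant. It is continuous because $u'=u_0$ on the frontier of $N$.

For $r=0$, the space $Z'$ is the disjoint union of a copy of $Z$, on which
$u=u'$, and of a cover of degree $4^m-1$, on which $u=u_0$. Extend the family
of cycles constantly to $r\in[-2,0]$. On the copy of $Z$, let $u$ move back
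from $u'$ to $u_1$ as $r$ goes from $0$ to $-1$, and keep $u=u_1$ for
$r\leq-1$.

Apply Theorem \ref{thm:approx} to the parameter space $T\times[-2,1]$, to its
closed subset $T\times\{-2\}$ and to the inverse image of $\sU$. Push the
resulting cycles forward to $Y\times X$. By (ii), their classes lie in one
piece of $\sR(\sU_{n+1})$. By (iii), they define a continuous map from
$T\times[-2,1]$ to this piece. This map vanishes when $r=1$ and when
$t\in\partial T$, since a graph over a negligible cycle is negligible. For
$r=-2$, it is the sum of the two graphs of $\gamma_t$, as $4^m-1$ and the
degree of $D\to Y$ are odd. \qed

\subsection{Proof of Theorem \ref{thm:norms}}

Write $\sR_n=\sR(\sU_n)$. The sums $\partial$ of the push-forwards by the
projections define a complex
\begin{equation}
\label{eq:cech}
\cdots\to\sR_3\to\sR_2\to\sR_1\to\sR_0\to0.
\end{equation}
It is the complex of a simplicial group $(\sR_n)_{n\geq1}$, augmented by
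$\sR_0=\sR(B)$.

Let $n\geq1$. The map $\sU_{n+1}\to\sU_n$ that forgets $x_{n+1}$ has a
section, which appends $x_1$. The composition in the other order can be
written as follows: append $x_1$, then forget $x_{n+1}$. By
Proposition \ref{prop:graphs}, we may append $x_{n+1}$ instead without
changing the effect on homotopy groups, and we then get the identity. By
symmetry, all the projections $\sR_{n+1}\to\sR_n$ are equivalences. Thus the
simplicial groups $(\pi_k(\sR_n))_{n\geq1}$ are constant. In view of
Lemma \ref{lem:descent}, the theorem follows from the next lemma.

\begin{lem}
The complex \eqref{eq:cech} is exact with bounds.
\end{lem}

\begin{proof}
Let $(\gamma_t)_{t\in T}$ be a family of effective cycles supported in
$\sU_n$, with $\partial\gamma_t$ negligible. Let $\beta_t$ be its push-forward
to $B$. By compactness, it suffices to work near one point $t_0\in T$.

The support of $\beta_{t_0}$ is a $G$-complex of dimension $\leq2$. Map its
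real points $b$ to fixed base points of the components $c(b)$. As $X(\C)$ is
simply connected, this extends equivariantly over the free cells, and then to
a neighbourhood in $B(\C)$. We get a continuous equivariant map $v$ whose
graph lies in $\sU$. After triangulating, we may assume that $T$ is a simplex
and that $v$ is defined on all the $\beta_t$. Choose $D\to B$ as in
Lemma \ref{lem:oddcover}. Theorem \ref{thm:approx}, applied to the pull-backs
of $\beta_t$ and $v$, gives rational maps $\hat v_t$.

Consider cycles on $B\times X^l$, for any $l$, whose components dominate
components of $\beta_t$. Define an operator $h_t$ on them: pull back to $D$,
then push forward by
\[
(b,w,x_1,\dots,x_l)\mapsto(b,\hat v_t(b,w),x_1,\dots,x_l).
\]
It preserves negligible cycles. It satisfies $\partial h_t+h_t\partial=\Id$
modulo $2$, because $D\to B$ has odd degree. The components of $\gamma_t$
contracted in $B$ are negligible, and we discard them. Then
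$\partial h_t(\gamma_t)=\gamma_t$ in $\sR_n$. By
Theorem \ref{thm:approx}\,(ii), the cycles $h_t(\gamma_t)$ have bounded degree
and lie in one compact subset of $\sU_{n+1}$. They therefore belong to one
piece of $\sR_{n+1}$.
\end{proof}

\section{Rationally connected varieties}
\label{sec:RC}

\subsection{Main result}

\begin{thm}
\label{thm:main}
If $X$ is rationally connected, then $K_j(X)=0$ for all $j\geq2$.
Equivalently, $\Phi_k$ is bijective for all $k\geq0$.
\end{thm}

We deduce it from the following proposition, which is proved in
\S\ref{subsec:proofprop}.

\begin{prop}
\label{prop:pi0}
Let $f:W\to X$ be a morphism between rationally connected varieties of
dimension $\geq3$. If $\pi_0(W(\R))\to\pi_0(X(\R))$ is bijective, then
$f_*:\Xi(W)\to\Xi(X)$ is an equivalence.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:birational}, we may assume that $\dim X\geq3$. Let $s$ be
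the number of components of $X(\R)$. If $s=0$, let $X'=C_-\times\P^2$.
Otherwise, let $X'=S\times\P^1$, where $S$ is a smooth projective model of the
surface
\[
y_1^2+y_2^2=-\prod_{i=1}^{2s}(x-i).
\]
In both cases, $X'$ is rationally connected and $X'(\R)$ has $s$ components.
By Lemmas \ref{lem:birational} and \ref{lem:surface}, we have $K_j(X')=0$ for
$j\geq2$.

Match the components of $X(\R)$ with those of $X'(\R)$. The
Stone--Weierstrass theorem provides a non-zero rational function $g$ on
$X\times X'$, invertible along the real locus, which is positive exactly on
the products of matching components. Over the open set where $g$ is
invertible, consider the conic bundle $y_1^2+y_2^2=gy_0^2$. Let
$W\to X\times X'$ be a smooth projective compactification of it.

The variety $W$ is rationally connected, as it is birational over $\C$ to
$X\times X'\times\P^1$. Its real locus is a circle bundle over $\{g>0\}$.
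Hence Proposition \ref{prop:pi0} applies to $W\to X$ and to $W\to X'$. By
\eqref{eq:KXi}, we get $K_j(X)\simeq K_j(X')=0$ for $j\geq2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:pi0}}
\label{subsec:proofprop}

Let us say that a functor $F$ with values in cycle groups is \emph{inert} if
$F(W)\to F(X)$ is an equivalence. This means that the cone of
$F(W)(\Delta^\bullet)\to F(X)(\Delta^\bullet)$ is acyclic.

\subsubsection{Cycles modulo both norms}

Let $C$ be $\P^1$ or $C_-$, with its map to $\P^1$. Remove from
$(W\times X\times C)(\C)$ the real points whose first two coordinates do not
lie in corresponding components, and call the result $\sU$. By
Theorem \ref{thm:norms}, both maps
\[
\sR(W\times C)\leftarrow\sR(\sU)\to\sR(X\times C)
\]
are equivalences. The graph of $f$ gives a section of the first, whose
composition with the second is $f_*$. Hence $\sR(-\times C)$ is inert.

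\subsubsection{Cycles modulo norms from $\C$}

Let $\bXi(X)=\Xi(X)/N_{\C/\R}\Xi(X_\C)$. It is the vector space over $\Z/2\Z$
with basis the geometrically integral curves in $X\times\P^1$ that dominate
$\P^1$. Define $\bXi_\pm(X)$ in the same way, with $C_\pm$ in place of
$\P^1$. Since $-(1+z^2)$ is a square on $C_-$, we have
$\bXi_-(X)=\sR(X\times C_-)$. Writing $\sR$ for $\sR(-\times\P^1)$, consider
the sequence of functors
\begin{equation}
\label{eq:six}
0\to\sR\xrightarrow{\alpha_-^*}\bXi_-\xrightarrow{\alpha_{-*}}\bXi
\xrightarrow{\alpha_+^*}\bXi_+\xrightarrow{\alpha_{+*}}\bXi\to\sR\to0.
\end{equation}
Its value at $X$ is a direct sum indexed by the geometrically integral curves
in $X\times\P^1$ that dominate $\P^1$. In the function field of such a curve,
at most one of $\pm(1+z^2)$ is a square. The corresponding summand has the
following dimensions.
\[
\begin{array}{l|cccccc}
&\sR&\bXi_-&\bXi&\bXi_+&\bXi&\sR\\ \hline
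1+z^2\text{ is a square}&0&0&1&2&1&0\\
-(1+z^2)\text{ is a square}&1&2&1&0&1&1\\
\text{neither is a square}&1&1&1&1&1&1
\end{array}
\]
In the first two rows, the maps into and out of the space of dimension $2$ are
the diagonal and the sum. In the third, the pull-backs are bijective and the
push-forwards vanish. So \eqref{eq:six} is exact. It is exact with bounds,
because the curves above a curve of bounded degree have bounded degree.

Next, $\alpha_+^*$ is an equivalence. In a suitable coordinate $z'$ on $C_+$,
the graph of $\alpha_+$ is the member $s=1$ of the family of curves
\[
z'^2-2zz'-s=0\qquad(0\leq s\leq1)
\]
in $\P^1\times\P^1$. They are all finite and flat over the first factor, and
they define a homotopy of morphisms $\bXi\to\bXi_+$. For $s=0$, the component
$z'=0$ only produces vertical cycles, and the component $z'=2z$ induces an
isomorphism.

By Lemma \ref{lem:descent}, the cones attached to the terms of \eqref{eq:six}
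form an acyclic total complex. Those of $\sR$ and $\bXi_-$ are acyclic, and
$\alpha_+^*$ is a quasi-isomorphism between the two middle ones. The remaining
cone must be acyclic. Thus $\bXi$ is inert.

\subsubsection{All cycles}

The group $\Xi(X_\C)$ is a permutation $G$-module. Letting $\sigma$ generate
$G$, we get a sequence, exact with bounds,
\[
0\to\Xi(X)\to\Xi(X_\C)\xrightarrow{1-\sigma}\Xi(X_\C)
\xrightarrow{N_{\C/\R}}\Xi(X)\to\bXi(X)\to0,
\]
and likewise for $W$. The functor $X\mapsto\Xi(X_\C)$ is inert by
\eqref{eq:complex}. Hence the cone $M$ attached to $\Xi$ satisfies
$H_k(M)\simeq H_{k+2}(M)$ for all $k\in\Z$. As $M$ is concentrated in
non-negative degrees, it is acyclic. \qed

\subsection{Applications}

Let $\CH_1(X_\C)_{\alg}$ denote the divisible group of algebraically trivial
classes.

\begin{cor}
\label{cor:chow}
If $X$ is rationally connected of dimension $d\geq1$, the map
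$\cl:\CH_1(X)\to H^{2d-2}_G(X(\C),\Z(d-1))_0$ is onto, and its kernel is
$N_{\C/\R}(\CH_1(X_\C)_{\alg})$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:main} and \eqref{eq:degreezero}, the map $\cl$ is onto and
its kernel consists of the classes of cycles connected to $0$ in $\sZ_1(X)$.
Norms of algebraically trivial cycles have this property.

Conversely, cut a semi-algebraic path in a Chow variety into arcs. We see that
a cycle connected to $0$ is a sum of cycles $\Gamma_*(t-t')$. Here $\Gamma$ is
a correspondence from a smooth projective real curve $C$, and $t$, $t'$ lie in
one component of $C(\R)$. The class of $t-t'$ belongs to the neutral component
of the real locus of the Jacobian of $C$, which is the image of the norm map.
\end{proof}

The next corollary halves Pfister's bound $2^d$. Results of this kind were
obtained in \cite{BW3}, and in dimensions $5$ and $7$ in \cite{Wu}, the latter
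under a hypothesis on torsion.

\begin{cor}
\label{cor:level}
Let $X$ be rationally connected of dimension $d\geq3$, with $X(\R)=\emptyset$.
Then $-1$ is a sum of $2^{d-1}$ squares in $\R(X)$.
\end{cor}

\begin{proof}
The sequence \eqref{eq:les} comes from a triangle of complexes. As
$K_d(X)=K_{d-1}(X)=0$, the cycle map modulo $2$
\[
\pi_{d-2}(\sZ_1(X),\Z/2\Z)\to H^d_G(X(\C),\Z/2\Z)
\]
is onto. A class in its source is carried by a semi-algebraic set of cycles of
dimension $\leq d-2$. The Zariski closure of this set has the same dimension,
so the class comes from a closed subvariety of $X$ of dimension $\leq d-1$.
Hence every element of $H^d_G(X(\C),\Z/2\Z)$ vanishes at the generic point of
$X$. In particular, the symbol $(-1)^d\in H^d(\R(X),\Z/2\Z)$ vanishes. By
\cite{OVV}, the Pfister form $\langle1,1\rangle^{\otimes d}$ is hyperbolic
over $\R(X)$. Its subforms of rank $2^{d-1}+1$ are then isotropic.
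\end{proof}

\section{Rationally connected fibrations}
\label{sec:fibrations}

\begin{thm}
\label{thm:fibration}
Let $f:X\to B$ be a morphism of smooth projective irreducible varieties with
rationally connected geometric generic fibre. If $f$ has a rational section
$s$, then $f_*:K_j(X)\to K_j(B)$ is bijective for all $j\geq2$.
\end{thm}

\begin{proof}
We reduce to Theorem \ref{thm:main} by a Weil restriction. Write $F=\R(B)$ as
an extension of degree $n$ of a field $F_0=\R(\P^a)$. Let $Y$ be a smooth
projective model over $\R$ of the Weil restriction of the generic fibre $X_F$
from $F$ to $F_0$. It is rationally connected, by \cite[Corollary 1.3]{GHS}.

A general point of $Y$ is a tuple $(x_1,\dots,x_n)$, with one point $x_i\in X$
above each point $b_i$ of a fibre of $B\dashrightarrow\P^a$. We choose $Y$ so
that the sum $x_1+\dots+x_n$ defines a morphism $\phi:Y\to\Sym^nX$.

The decomposition $F\otimes_{F_0}F=F\times F'$ gives a map
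$\iota:X\dashrightarrow Y$, defined on all of $X_F$. It sends a point $x$
above $b_1$ to $(x,s(b_2),\dots,s(b_n))$. As rational maps to $\Sym^{n+1}X$,
we have
\begin{equation}
\label{eq:weil}
\phi\circ\iota+s\circ f=\Id+\phi\circ\iota\circ s\circ f.
\end{equation}

Blow up $X$ away from $X_F$ so that $\iota$ becomes a morphism. Then blow up
$B$ so that $s$ lifts to a morphism, and finally blow up the source of $f$ so
that $f$ lifts. By Lemma \ref{lem:birational}, none of this alters the groups
$K_j$. Morphisms from smooth varieties to symmetric powers act on cycles as
finite correspondences, continuously and additively \cite{FL}. They therefore
act on $\Xi^-$.

For $j\geq2$, we have $K_j(Y)=0$ by Theorem \ref{thm:main}. So
\eqref{eq:weil} gives $s_*f_*=\Id$ on $K_j(X)$. Since $f_*s_*=\Id$, the
theorem follows.
\end{proof}

\begin{example}
If $B$ is a curve, then $K_j(B)=0$ for $j\geq2$. The conclusions of
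Theorems \ref{th:A} and \ref{th:B} thus hold for the total space of any
rationally connected fibration with a section over a real curve. By
\cite[Theorem 1]{Wu}, a section always exists when $B(\R)=\emptyset$.
\end{example}

Wu's theorem on the real integral Hodge conjecture concerns the degree $j=2$
and requires no section. Our argument leaves its analogue in higher degrees
open.

\begin{question}
\label{q:section}
Let $f:X\to B$ be a rationally connected fibration between smooth projective
irreducible real varieties. Is $f_*:K_j(X)\to K_j(B)$ bijective for all
$j\geq3$?
\end{question}

\end{document}
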